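\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}} \newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}} \newcommand{\N}{\mathbb{N}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\ls}{\lesssim} \newcommand{\gs}{\gtrsim}
\newcommand{\lb}{\langle} \newcommand{\rb}{\rangle}
\newcommand{\eps}{\varepsilon} \newcommand{\tD}{\widetilde{\Delta}}
\newcommand{\wk}{\rightharpoonup}
\theoremstyle{plain} \newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma} \newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition} \newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The quintic NLS with large data]{The quintic nonlinear Schr\"odinger
equation with large data on Zoll manifolds and other compact three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

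\begin{abstract}
The defocusing energy-critical equation $i\partial_tu+\Delta u=|u|^4u$ is shown
to be globally well-posed for arbitrary data in $H^s(M)$, $s\geq1$, if $M$ is a
three-dimensional Zoll manifold, the product of a circle with a Zoll surface,
or a Berger sphere. This removes the smallness assumption from the theorems of
Herr and Herr--Strunk and settles two problems raised by
Pausader--Tzvetkov--Wang. The result follows from a criterion, valid on every
closed three-manifold, which involves only two estimates for the linear flow.
\end{abstract}
\maketitle

\section{Introduction and main result}\label{sect:intro}
\noindent
Throughout, $(M,g)$ is a closed connected smooth Riemannian three-manifold with
Laplace--Beltrami operator $\Delta$. We study the initial value problem
\begin{equation}\label{eq:nls}
i\partial_tu+\Delta u=\pm|u|^4u,\qquad u(0)=\phi\in H^s(M).
\end{equation}
Along smooth solutions the mass and the energy
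\begin{equation}\label{eq:cons}
\int_M|u|^2\,dx,\qquad \int_M\tfrac12|\nabla u|^2\pm\tfrac16|u|^6\,dx
\end{equation}
are constant. For the upper, defocusing sign they bound the $H^1$-norm. This
does not exclude blow-up, because the Euclidean scaling
$u\mapsto\lambda^{1/2}u(\lambda^2t,\lambda x)$ preserves both the equation and
the energy. On $\R^3$, global existence is a theorem of
Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT}. On a compact manifold
one must also prevent the same energy from concentrating over and over again.

Burq--G\'erard--Tzvetkov \cite{BGT05} treated sub-quintic powers on $\S^3$ and
$\S^1\times\S^2$. For \eqref{eq:nls}, local well-posedness in $H^1$ and global
well-posedness for small data were proved by Herr--Tataru--Tzvetkov \cite{HTT}
on $\T^3$, by Herr \cite{H13} on Zoll manifolds, and by Herr--Strunk \cite{HS}
on $\S^1\times\S^2$ and, more generally, under the assumption of a trilinear
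estimate. Large data were reached on flat tori by Ionescu--Pausader \cite{IP}
and Strunk \cite{St}, and on the round sphere by Pausader--Tzvetkov--Wang
\cite{PTW}. See \cite{Kw} for tori of higher dimension and \cite{CW} for the
focusing problem on $\T^3$. The introduction of \cite{PTW} lists Zoll manifolds
and $\S^1\times\S^2$ as open problems, and notes that no general result is
available even if a good linear theory is assumed. The large data problem on
$\S^1\times\S^2$ is still recorded as open in \cite{DZZ}. We prove

\begin{theorem}\label{thm:main}
Let $s\geq1$, and let $(M,g)$ be
\begin{enumerate}
\item[(i)] a closed three-manifold with periodic geodesic flow, for instance
any Zoll manifold, or
\item[(ii)] the product of a circle of any length with a closed surface with
periodic geodesic flow, for instance $\S^1\times\S^2$, or
\item[(iii)] a Berger sphere, that is, the round $\S^3$ with its Hopf fibres
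stretched by any constant factor.
\end{enumerate}
Then the defocusing problem \eqref{eq:nls} is globally well-posed in $H^s(M)$
for data of arbitrary size. The focusing problem is locally well-posed in
$H^s(M)$, and globally well-posed for data which are small in $H^1(M)$.
\end{theorem}

Theorem \ref{thm:main-tech} below is more precise and more general. It applies
to every $M$ which satisfies the two linear conditions of Definition
\ref{def:LE}. On Berger spheres, and in (ii) for surfaces of non-constant
curvature, even the local $H^1$ theory appears to be new.

The proof has three parts. First, a linear estimate implies the trilinear
estimate of \cite{H13,HS} on any closed three-manifold. Galilean invariance and
multilinear eigenfunction bounds are replaced by counting the space-time cells
on which the low frequency wave is large. On each cell we use a localized
spectral cluster bound, a tool which also appears in \cite{PTW}. Second, we
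bound a critical norm of the solution in terms of its Euclidean blow-up limits.
The use of \cite{CKSTT} as a black box, the weak critical norm and the
extinction property go back to \cite{IPS,IP}. Kwak \cite{Kw} introduced, on
tori, the idea of taking weak limits of the nonlinear solutions and identifying
their scattering data in a weak sense. We combine this idea with Bessel's
inequality, so that no induction on energy and no approximate solutions are
needed. Third, we verify the linear conditions, adapting Bourgain's method for
large values of exponential sums \cite{B89,B93}, see also \cite{KV}. For other
reductions of the flow on Zoll manifolds to the circle see \cite{H13,HuS}.

Section \ref{sect:not} fixes the function spaces and the linear conditions.
Section \ref{sect:est} derives the trilinear estimate. Section \ref{sect:main}
contains the precise theorem and its proof. The linear conditions are verified
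in the Appendix.

\section{Notation and function spaces}\label{sect:not}
\noindent
Let $\Lambda=\sqrt{-\Delta}$, and let $N,N_j$ range over $1,2,4,\ldots$. Fix an
even $\beta\in C_0^\infty((-2,2))$ which equals $1$ on $[-1,1]$ and is
nonincreasing on $[0,\infty)$. Put
\[
P_1=\beta(\Lambda),\quad P_N=\beta(\Lambda/N)-\beta(2\Lambda/N)\ \ (N\geq2),
\quad S_N=\beta(\Lambda/2N).
\]
We say that $f$ \emph{has frequency $N$} if its $\Lambda$-spectrum lies in
$[N/2,2N]$, or in $[0,2]$ for $N=1$. In that case $S_Nf=f$. By
\cite[Section 2]{BGT04}, the kernels of $P_N$, $S_N$ and $N^{-1}\nabla P_N$ are
$O(N^3(1+Nd(x,y))^{-4})$, which gives the Bernstein inequalities, and
$\|f\|_{L^{10}}^2\ls\sum_N\|P_Nf\|_{L^{10}}^2$. We use
$\lb f,h\rb_{H^1}=\lb(1-\Delta)f,h\rb_{L^2}$.

Let $U^p$ be the atomic space generated by the step functions
$\sum_k\chi_{[t_k,t_{k+1})}\phi_k$ with $\sum_k\|\phi_k\|_{L^2}^p=1$. Let $V^p$
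be the space of right-continuous $L^2$-valued functions of bounded
$p$-variation which vanish at $-\infty$. Set $U^p_\Delta=e^{it\Delta}U^p$ and
$V^p_\Delta=e^{it\Delta}V^p$. For $q>2$ one has
$U^2_\Delta\subset V^2_\Delta\subset U^q_\Delta\subset L^\infty L^2$, see
\cite{HHK}. For $I=[a,b)$ define
\begin{gather*}
\|u\|_{X^s(I)}^2=\sum_NN^{2s}\|\chi_IP_Nu\|_{U^2_\Delta}^2,\qquad
\|u\|_{Y^s(I)}^2=\sum_NN^{2s}\|\chi_IP_Nu\|_{V^2_\Delta}^2,\\
\|u\|_{Z(I)}^6=\sum_NN^2\|P_Nu\|_{L^6(I\times M)}^6 .
\end{gather*}
The first two norms are equivalent to those of \cite{H13}. Write
$\mathcal I(f)(t)=\int_a^te^{i(t-t')\Delta}f(t')\,dt'$. The following facts do
not depend on the geometry.

\begin{lemma}[{\cite[Lemmas 2.4 and 2.5]{H13}}]\label{lem:uv}
\emph{a)} We have $\|e^{it\Delta}\phi\|_{X^s(I)}\ls\|\phi\|_{H^s}$. If
$P_Nf\in L^1(I;L^2)$ for all $N$, then
\[
\|\mathcal I(f)\|_{X^s(I)}\ls\sup_{\|v\|_{Y^{-s}(I)}\leq1}
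\Big|\sum_N\int_I\int_Mf\,\overline{P_Nv}\,dx\,dt\Big|.
\]
\emph{b)} If a trilinear map into $L^2(I\times M)$ has norm at most $C_1$ on
$(U^6_\Delta)^3$ and at most $C_2\leq C_1$ on $(U^2_\Delta)^3$, then its norm on
$(V^2_\Delta)^3$ is $\ls C_2(1+\log(C_1/C_2))^3$.
\end{lemma}

For each $N$, divide $[0,1)$ into \emph{$N$-intervals} of length $N^{-2}$, and
divide $M$ into Borel sets of diameter at most $N^{-1}$ and volume
$\sim N^{-3}$. The products are the \emph{$N$-cells}. A \emph{wave of frequency
$N$} is a function $u=e^{it\Delta}f$, where $f$ has frequency $N$ and
$\|f\|_{L^2}\leq1$. It satisfies $|u|\ls N^{3/2}$. Let $m(A)$ be the number of
$N$-cells on which $\sup|u|>N^{3/2}/A$, and let $m_k(A)$ be the number of those
lying over the $k$-th $N$-interval.

\begin{definition}\label{def:LE}
$M$ satisfies the \emph{large value condition} if, uniformly for all $N$ and
all waves of frequency $N$,
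\begin{equation}\tag{L}
m(A)\ls A^{9/2}\qquad\text{for }1\leq A\leq N^{10/21}.
\end{equation}
It satisfies the \emph{extinction condition} if, as $T\to\infty$,
\begin{equation}\tag{E}
\kappa(T):=\sup\big\{N^{-3}\|S_Ne^{it\Delta}\|_{L^1\to L^\infty}:
TN^{-2}\leq|t|\leq T^{-1}\big\}\to0 .
\end{equation}
\end{definition}

By Lemma \ref{lem:const} below, (L) follows from the scale-invariant Strichartz
estimate in $L^{9/2}([0,1]\times M)$.

\section{Linear and multilinear estimates}\label{sect:est}
\noindent
Multiplying $g$ by a constant does not affect Theorem \ref{thm:main}, by
scaling. Thus the next result, proved in Appendix \ref{app}, reduces that
theorem to Theorem \ref{thm:main-tech}.

\begin{prop}\label{prop:ex}
After multiplication of the metric by a constant, each manifold in Theorem
\ref{thm:main} satisfies \emph{(L)} and \emph{(E)}.
\end{prop}

We first collect estimates which hold on every $M$.

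\begin{lemma}\label{lem:known}
\emph{a)} A wave $u$ of frequency $N$ satisfies
\[
\|u\|_{L^{10/3}([0,1]\times M)}\ls N^{3/10},\qquad
\|u\|_{L^2([0,1];L^6)}\ls N^{1/2}.
\]
\emph{b)} For $\lambda\geq0$ and $r\geq(1+\lambda)^{-1}$ we have
$\|\chi_{[\lambda,\lambda+1]}(\Lambda)f\|_{L^2(B(x,r))}\ls r^{1/2}\|f\|_{L^2}$.

\noindent\emph{c)} There is $C_0\geq1$ with the following property. If
$f_0,\ldots,f_5$ have frequencies $N_0,\ldots,N_5$, and one of these, say $N$,
exceeds $C_0$ times each of the others, then
$|\int_M\prod_jf_j\,dx|\ls_\gamma N^{-\gamma}\prod_j\|f_j\|_{L^2}$ for every
$\gamma$.
\end{lemma}

\begin{proof}
Part a) is \cite[Theorem 1]{BGT04}. Part b) is established in
\cite[proof of (4.1)]{So}, see also \cite[Lemma 2.3]{PTW}. Part c) is the
six-factor form of \cite[Lemma 3.3]{H13}. To see it, localize all factors to a
chart and apply the semiclassical calculus \cite[Proposition 2.1]{BGT04} with
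$h=1/N$. Up to errors $O(N^{-\infty})$, the factor of frequency $N$ has Fourier
support in $|\xi|\geq cN$, and for large $C_0$ the other five have Fourier
support in $|\xi|\leq cN/10$.
\end{proof}

\begin{lemma}\label{lem:const}
Suppose that $\|u\|_{L^q([0,1);L^r)}\leq C_N$ for all waves $u$ of frequency
$N$, where $1\leq q,r\leq\infty$. Let $u^*$ be equal to $\sup_Q|u|$ on each
$N$-cell $Q$. Then $\|u^*\|_{L^q([0,1);L^r)}\ls C_N$. In particular,
\begin{equation}\label{eq:count}
m_k(A)\ls A^2,\qquad m(A)\ls NA^{10/3},\qquad\sum_km_k(A)^{1/3}\ls NA^2.
\end{equation}
\end{lemma}

\begin{proof}
Each $u_j=(4N^2)^{-j}\Delta^ju$ is a wave of frequency $N$. Taylor expansion in
time and the kernel bound for $S_N$ give
\[
u^*(t,x)\ls\sum_{j\geq0}\frac{4^j}{j!}\int_MN^3(1+Nd(x,y))^{-4}|u_j(t,y)|\,dy,
\]
and Schur's test proves the first claim. For \eqref{eq:count} take
$(q,r)=(\infty,2)$, $(\frac{10}3,\frac{10}3)$, $(2,6)$ and use Lemma
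\ref{lem:known} a).
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $u_1$ be a wave of frequency $N_1\geq N$, and let $Q$ be an $N$-cell. Then
$N^2\int_Q|u_1|^2\ls R^{-1}$, where $R=\min\{N_1/N,N\}$.
\end{lemma}

\begin{proof}
We may assume that $Q\subset[0,N^{-2}]\times B$ with a ball $B$ of radius
$2/N$. Split $u_1=\sum_kw_k$ according to $\Lambda^2\in[kN^2,(k+1)N^2)$. Choose
a Schwartz function $\vartheta$ with $|\vartheta|\geq1$ on $[0,1]$ and
$\operatorname{supp}\widehat\vartheta\subset[-1,1]$. The time Fourier supports
of the functions $\vartheta(N^2t)w_k$ have bounded overlap. Hence
\[
N^2\int_Q|u_1|^2\ls\sum_k\sup_t\|w_k(t)\|_{L^2(B)}^2 .
\]
The $\Lambda$-spectrum of $w_k$ lies in $O(1+N^2/N_1)$ unit intervals. By Lemma
\ref{lem:known} b) and Cauchy--Schwarz, the $k$-th term is
$\ls(1+N^2/N_1)N^{-1}\|w_k(0)\|_{L^2}^2$. Summation in $k$ completes the proof.
\end{proof}

For the rest of this section we assume (L), and $I$ denotes an interval with
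$|I|\leq1$. For $A>N^{10/21}$ we have $N<A^{2.1}$, so (L) and \eqref{eq:count}
imply
\begin{equation}\label{eq:all}
m(A)\ls A^{11/2}\qquad\text{for all }A\geq1 .
\end{equation}
Summing over dyadic levels gives $\|u\|_{L^q([0,1]\times M)}\ls N^{3/2-5/q}$ for
waves of frequency $N$ and $q>11/2$. Passing to atoms, we obtain for all $u$ of
frequency $N$
\begin{equation}\label{eq:str}
\|u\|_{L^q(I\times M)}\ls N^{\frac32-\frac5q}\|u\|_{U^q_\Delta}
\ls N^{\frac32-\frac5q}\|u\|_{V^2_\Delta}\qquad(\tfrac{11}2<q<\infty).
\end{equation}
In particular $\|u\|_{Z(I)}+\|u\|_{L^{10}(I\times M)}\ls\|u\|_{Y^1(I)}$ for
every $u\in Y^1(I)$.

\begin{prop}\label{prop:tri}
There is $\delta_0>0$ such that waves $u_j$ of frequencies
$N_1\geq N_2\geq N_3$ satisfy
\[
\|u_1u_2u_3\|_{L^2([0,1]\times M)}\ls
\Big(\frac{N_3}{N_1}+\frac1{N_2}\Big)^{\delta_0}N_2N_3 .
\]
\end{prop}

\begin{proof}
Let $u$ be a wave of frequency $N\leq N_1$, and let $A\geq1$. Denote by $E$ the
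union of the $m(A)$ cells on which $\sup|u|>N^{3/2}/A$. Put $\rho=N_1/N$,
$R=\min\{\rho,N\}$ and $\mu=N^2\int_E|u_1|^2$. Lemma \ref{lem:smooth} and
conservation of the $L^2$-norm give
\begin{equation}\label{eq:mu}
\mu\ls\sum_k\min\{1,m_k(A)/R\}.
\end{equation}
We claim that $\mu\ls A^{3.9}$.

{\it a) The case $A>N^{10/21}$.} If $\rho\geq N^{1/3}$, then \eqref{eq:mu} and
\eqref{eq:count} yield
\[
\mu\ls R^{-1/3}\sum_km_k(A)^{1/3}\ls N^{8/9}A^2\leq A^{3.9}.
\]
If $\rho<N^{1/3}$, we use $|E|\ls N^{-4}A^{10/3}$, H\"older's inequality and
Lemma \ref{lem:known} a):
\[
\mu\ls N^2|E|^{2/5}N_1^{3/5}\ls NA^{4/3}\rho^{3/5}\leq N^{6/5}A^{4/3}\leq A^{3.9}.
\]

{\it b) The case $A\leq N^{10/21}$.} If $\rho\geq A^{3/5}$, then
$R\geq A^{3/5}$, and $\mu\ls m(A)/R\ls A^{3.9}$ by (L). Otherwise put
$A_1=A\rho^{1/3}\leq N_1^{10/21}$. Condition (L) for $u_1$, summed over dyadic
levels, shows that the integral of $|u_1|^2$ over $\{|u_1|>N_1^{3/2}/A_1\}$ is
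$\ls N_1^{-2}A_1^{5/2}$. Since $|E|\ls N^{-5}A^{9/2}$, we get
\[
\mu\ls N^2\big(N_1^3A_1^{-2}|E|+N_1^{-2}A_1^{5/2}\big)
\ls\rho^{7/3}A^{5/2}\leq A^{3.9}.
\]

{\it c) Conclusion.} By \eqref{eq:mu} and \eqref{eq:all} we also have
$\mu\ls A^{5.5}/R$. A geometric mean with the claim gives
$\mu\ls A^{3.95}R^{-1/32}$. Summing over dyadic $A$, we find for the measure
$d\nu=|u_1|^2dx\,dt$ on $[0,1]\times M$ and $r>3.95$ that
\[
\|u\|_{L^r(\nu)}\ls N^{\frac32-\frac2r}R^{-\frac1{32r}}.
\]
Apply this to $u_2$ with $r_2=3.98$, and to $u_3$ with the exponent $r_3>4$
given by $1/r_2+1/r_3=1/2$. Then
\[
\|u_2u_3\|_{L^2(\nu)}\ls N_2N_3\Big(\frac{N_3}{N_2}\Big)^{\frac2{r_2}-\frac12}
\Big(\frac{N_2}{N_1}+\frac1{N_2}\Big)^{\frac1{32r_2}} .
\]
Both exponents are positive, which proves the proposition.
\end{proof}

For $u$ of frequency $N$ and a small $\theta>0$, fixed in the next proof, set
\[
a(u)=N\|u\|_{V^2_\Delta},\quad y(u)=N^{1/3}\|u\|_{L^6(I\times M)},\quad
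z(u)=a(u)^{1-\theta}y(u)^\theta .
\]
By \eqref{eq:str}, $y(u)\ls z(u)\ls a(u)$.

\begin{coro}\label{cor:tri}
There are $\delta,\theta\in(0,\frac12)$ such that, for $u_j\in V^2_\Delta$ of
frequencies $N_1\geq N_2\geq N_3$,
\[
\|u_1u_2u_3\|_{L^2(I\times M)}\ls\Big(\frac{N_3}{N_1}+\frac{|I|}{N_2}\Big)^\delta
\|u_1\|_{V^2_\Delta}z(u_2)z(u_3).
\]
\end{coro}

\begin{proof}
Let $G=\max\{N_3/N_1,1/N_2\}$. We use H\"older's inequality either with three
factors in $L^6_{t,x}$, or with $u_1\in L^\infty L^2$ and
$u_2,u_3\in L^4L^\infty$. By \eqref{eq:str} and Bernstein's inequality,
\begin{equation}\label{eq:crude}
\|u_1u_2u_3\|_{L^2(I\times M)}\ls
\min\big\{(N_1/N_3)^{\frac23},|I|^{\frac16}N_2^{\frac13}\big\}
\|u_1\|_{U^6_\Delta}y(u_2)y(u_3).
\end{equation}
The minimum is at most $G^{-1}$, and at most $|I|^{1/6}G^{-1}$ if $G=1/N_2$.
Thus the product has norm $\ls G^{-1}N_2N_3$ on $(U^6_\Delta)^3$. Proposition
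\ref{prop:tri}, applied to atoms, gives the norm $\ls G^{\delta_0}N_2N_3$ on
$(U^2_\Delta)^3$. By Lemma \ref{lem:uv} b),
\[
\|u_1u_2u_3\|_{L^2(I\times M)}\ls G^{\delta_0/2}\|u_1\|_{V^2_\Delta}a(u_2)a(u_3).
\]
Take the geometric mean with \eqref{eq:crude}, giving the latter a small weight
$\theta$.
\end{proof}

\section{The main result}\label{sect:main}
\noindent
Put $F(u)=\pm|u|^4u$. A \emph{solution} is a continuous $H^1$-valued function
which belongs to $X^1$ locally in time and satisfies
$u(t)=e^{it\Delta}\phi-i\mathcal I(F(u))(t)$. By time reversal we only consider
$t\geq0$.

\begin{theorem}\label{thm:main-tech}
Let $M$ be a closed three-manifold which satisfies \emph{(L)}, and let
$s\geq1$.
\begin{enumerate}
\item \emph{(Local well-posedness)} For each $\phi_*\in H^1(M)$ there are
$\eps,T>0$ such that every $\phi\in H^s(M)$ with $\|\phi-\phi_*\|_{H^1}<\eps$
has a unique solution $u\in C([0,T);H^s)\cap X^s([0,T))$. It conserves
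\eqref{eq:cons}, and the map $\phi\mapsto u$ is Lipschitz on bounded subsets of
$H^s$. If $\|\phi\|_{H^1}$ is small, then $u$ is global.
\item \emph{(Global well-posedness for large data)} Assume also \emph{(E)}, and
take the defocusing sign. Then the solution is global for every
$\phi\in H^s(M)$. With $C$ depending only on $M$, $s$ and an upper bound for
$\|\phi\|_{H^1}$,
\[
\|u\|_{X^1([t,t+1))}\leq C,\qquad\|u(t)\|_{H^s}\leq Ce^{Ct}\|\phi\|_{H^s}
\qquad(t\geq0).
\]
For every $T$, the map $\phi\mapsto u\in X^s([0,T))$ is Lipschitz on bounded
subsets of $H^s$.
\end{enumerate}
\end{theorem}

\subsection{Nonlinear estimates and local theory}
Let $\|u\|_{Z'}=\|u\|_Z^\theta\|u\|_{Y^1}^{1-\theta}$, and let $\widetilde u$
stand for $u$ or $\overline u$.

\begin{prop}\label{prop:quintic}
Let $|I|\leq1$ and $s\geq1$. With all norms taken on $I$,
\begin{equation}\label{eq:quintic}
\Big\|\mathcal I\Big(\prod_{j=1}^5\widetilde u_j\Big)\Big\|_{X^s}\ls
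\sum_\pi\|u_{\pi1}\|_{Y^s}\|u_{\pi2}\|_{Y^1}\|u_{\pi3}\|_{Z'}
\|u_{\pi4}\|_{Y^1}\|u_{\pi5}\|_{Z'},
\end{equation}
where $\pi$ runs over all permutations. Moreover, if $v$ has frequency $N_0$
and $L\geq1$, then
\begin{equation}\label{eq:weak}
\Big|\int_I\int_MF(u)\overline v\Big|\ls\|u\|_{Y^1}^5
\Big((L^{-\frac\delta2}+|I|^\delta)\frac{\|v\|_{V^2_\Delta}}{N_0}
+L^{\frac53}\frac{\|v\|_{L^6(I\times M)}}{N_0^{5/3}}\Big).
\end{equation}
\end{prop}

\begin{proof}
Let $v$ have frequency $N_0$, and let $w_j=\chi_IP_{N_j}u_j$. By symmetry we may
assume $N_1\geq\ldots\geq N_5$. We claim that
\[
\Big|\int_I\int_M\overline v\prod_{j=1}^5\widetilde w_j\Big|\ls\omega\,
N_0^{-1}\|v\|_{V^2_\Delta}\,a(w_1)a(w_2)z(w_3)a(w_4)z(w_5),
\]
where, with $\omega_0=(N_5/N_1+|I|/N_3)^\delta$ and any $\gamma$,
\[
\omega=\begin{cases}
\omega_0(N_4/N_1+1/N_2)^\delta&\text{if }N_0/C_0\leq N_1\leq C_0N_0,\\
\omega_0(N_0/N_1)^2&\text{if }C_0N_0<N_1\leq C_0N_2,\\
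|I|^{2/3}\max\{N_0,N_1\}^{-\gamma}&\text{otherwise.}
\end{cases}
\]
In the first two cases apply Corollary \ref{cor:tri} to both factors of
$\|w_1w_3w_5\|_{L^2}\|vw_2w_4\|_{L^2}$. In the second factor the highest
frequency is comparable to $N_0$ in the first case, and equals $N_2\sim N_1$ in
the second. In the third case use Lemma \ref{lem:known} c), with $w_3,w_5$ in
$L^6L^2$ and the other factors in $L^\infty L^2$.

Summing the geometric series, we find
\[
(N_0/N_1)^{s-1}\sum_{N_2,\ldots,N_5}\omega\ls\min\{N_0/N_1,N_1/N_0\}^2 .
\]
We have $a(w_j)\ls\|u_j\|_{Y^1}$ and $z(w_j)\ls\|u_j\|_{Z'}$. So Schur's test in
$(N_0,N_1)$ and Lemma \ref{lem:uv} a) give \eqref{eq:quintic}.

For \eqref{eq:weak} fix $N_0$. The sum of $\omega$ over all $N_1,\ldots,N_5$
with $N_5<N_0/L$ is $\ls L^{-\delta/2}+|I|^\delta$, because $N_5/N_1\leq C_0/L$
in the first two cases. In the remaining terms $N_j\geq N_0/L$ for all
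$j\geq1$. There we put all six factors in $L^6$ and sum the bounds
$\|w_j\|_{L^6}\ls N_j^{-1/3}\|u\|_{Y^1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main-tech} (1)]
Let $u_*=e^{it\Delta}\phi_*$ and $I=[0,T)$. Consider the continuous functions
with $\|u-u_*\|_{X^1(I)}\leq r\leq1$. They satisfy
$\|u\|_Z\ls r+\|u_*\|_Z$. Each term in \eqref{eq:quintic} has two factors in
$Z'$. Hence, with constants depending on $\|\phi_*\|_{H^1}$, the map
$u\mapsto\mathcal I(F(u))$ has Lipschitz constant $O((r+\|u_*\|_Z)^\theta)$ on
this set, and $\|\mathcal I(F(u_*))\|_{X^1}\ls\|u_*\|_Z^{2\theta}$. Note that
$\|u_*\|_{Z(I)}\to0$ as $T\to0$. Choosing $r$, then $T$, then $\eps$ small, we
obtain a contraction.

The same estimate, with general $s$, shows that the iterates converge in $X^s$
and gives Lipschitz dependence. On short intervals it gives uniqueness among
all solutions. The conservation laws follow by approximation with $H^2$ data.
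For $\phi_*=0$ we can take $T=1$. For small data and either sign, the
conservation laws and Sobolev's inequality keep the $H^1$-norm small, so the
construction can be iterated.
\end{proof}

\begin{lemma}\label{lem:ZX}
Let $u\in X^1(I)$ be a solution with $|I|\leq1$,
$\|u\|_{L^\infty(I;H^1)}\leq B$ and $\|u\|_{Z(I)}\leq K$. Then
$\|u\|_{X^1(I)}\leq C(B,K)$.
\end{lemma}

\begin{proof}
On each subinterval $J$, \eqref{eq:quintic} gives
\[
\|u\|_{X^1(J)}\leq C_1B+C_1\|u\|_{Z(J)}^{2\theta}\|u\|_{X^1(J)}^{5-2\theta}.
\]
Therefore $\|u\|_{X^1(J)}\leq2C_1B$ for all sufficiently short $J$. Also, there
is $\eta=\eta(B)>0$ such that $\|u\|_{Z(J)}\leq\eta$ and
$\|u\|_{X^1(J)}\leq4C_1B$ together imply $\|u\|_{X^1(J)}\leq2C_1B$. Adjoining
short intervals one at a time, we obtain $\|u\|_{X^1(J)}\leq2C_1B$ whenever
$\|u\|_{Z(J)}\leq\eta$. Finally, $I$ is a union of at most $1+(K/\eta)^6$ such
intervals.
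\end{proof}

\subsection{Euclidean limits}
From now on the sign is defocusing and (E) holds. On $\R^3$ we write
$P_L=\beta(|\nabla|/L)-\beta(2|\nabla|/L)$ for $L\in2^\Z$.

\begin{lemma}\label{lem:eucl}
Let $J\neq\emptyset$ be a closed interval. Let $U:\R\to\dot H^1(\R^3)$ be weakly
continuous, with $\|\nabla U(s)\|_{L^2}\leq B$ and $U\in L^{10}(J\times\R^3)$.
Assume that
\begin{equation}\label{eq:limit}
i\partial_sU+\Delta U=\chi_JF(U)
\end{equation}
in the sense of distributions. Then $\psi=\lim_{s\to-\infty}e^{-is\Delta}U(s)$
exists in $\dot H^1$, and
\begin{equation}\label{eq:eucl}
\sum_{L\in2^\Z}L^2\|P_LU\|_{L^6(J\times\R^3)}^6\leq C_*(B)\|\nabla\psi\|_{L^2}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $s_0\in J$. By \cite[Theorem 1.1]{CKSTT} there is a global solution
$V\in C(\R;\dot H^1)$ of the defocusing equation with $V(s_0)=U(s_0)$ and
$\|V\|_{L^{10}(\R\times\R^3)}\leq C(B)$. On $J$, the difference $U-V$ is the
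Duhamel integral of $F(U)-F(V)\in L^\infty L^{6/5}$. By the endpoint Strichartz
estimate \cite{KT} it lies in $L^{10/3}(J'\times\R^3)$ for compact
$J'\subset J$. If $U=V$ at some point of $J'$, then on $J'\times\R^3$
\[
\|U-V\|_{L^{10/3}}\ls\big(\|U\|_{L^{10}}^4+\|V\|_{L^{10}}^4\big)\|U-V\|_{L^{10/3}}.
\]
Using short intervals we conclude that $U=V$ on $J$. Outside $J$, $U$ is a free
wave.

Now divide $\R$ into $O_B(1)$ intervals on which $\|V\|_{L^{10}}$ is small. The
Strichartz estimates and
$\|\nabla F(V)\|_{L^2L^{6/5}}\ls\|V\|_{L^{10}}^4\|\nabla V\|_{L^{10}L^{30/13}}$
show that $V$ scatters, and that
$\|\nabla V\|_{L^6L^{18/7}}\ls_B\|\nabla V(s)\|_{L^2}$ for every $s$. Hence
$\psi$ exists, and letting $s\to\inf J$ we get
$\|\nabla V\|_{L^6L^{18/7}}\ls_B\|\nabla\psi\|_{L^2}\leq B$. By Bernstein's
inequality, the left side of \eqref{eq:eucl} is
$\ls\sum_L\|P_L\nabla V\|_{L^6L^{18/7}}^6\ls\|\nabla V\|_{L^6L^{18/7}}^6$.
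\end{proof}

A \emph{frame} is a sequence $(N_n,t_n,x_n)$ with $N_n\to\infty$, $t_n\to0$ and
$x_n\in M$. We identify $T_{x_n}M$ isometrically with $\R^3$ and set
$\Psi_n(z)=\exp_{x_n}(z/N_n)$. The metrics $N_n^2\Psi_n^*g$ converge to the
Euclidean one in $C^\infty_{\rm loc}$. For a bounded sequence $f_n$ in $H^1(M)$
we write $f_n\wk f$ if $N_n^{-1/2}f_n\circ\Psi_n\to f$ in distributions. Such a
limit always exists along a subsequence. It belongs to
$\dot H^1(\R^3)\subset L^6$, and $\|\nabla f\|_{L^2}\leq\liminf\|f_n\|_{H^1}$.

For $\zeta\in C_0^\infty(\R^3)$ and large $n$ put
$\zeta_n=N_n^{1/2}\zeta\circ\Psi_n^{-1}$. Then
$\|\zeta_n\|_{H^1}\to\|\nabla\zeta\|_{L^2}$, and $f_n\wk f$ implies
$\lb f_n,\zeta_n\rb_{H^1}\to\lb f,\zeta\rb_{\dot H^1}$. Moreover,
\begin{equation}\label{eq:zeta}
\|\zeta_n\|_{L^r}+N_n^{-2}\|\Delta\zeta_n\|_{L^r}\ls_\zeta N_n^{\frac12-\frac3r}.
\end{equation}

\begin{lemma}\label{lem:limit}
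Fix a frame.

\noindent\emph{a)} Let $u_n\in C(\R;H^1)$ solve
$i\partial_tu_n+\Delta u_n=\chi_{I_n}F(u_n)$, where $t_n\in I_n$,
$\|u_n(t)\|_{H^1}\leq B$, and $\|u_n\|_{L^{10}(I_n\times M)}$ is bounded. Along
a subsequence, the intervals $N_n^2(I_n-t_n)$ converge to an interval $J$, and
$u_n(t_n+sN_n^{-2})\wk U(s)$ for all $s$, with $U$ as in Lemma \ref{lem:eucl}.

\noindent\emph{b)} If $f_n\wk f$, $s_n\to s$ and $L\in2^\Z$, then
$e^{is_nN_n^{-2}\Delta}f_n\wk e^{is\Delta}f$ and $P_{LN_n}f_n\wk P_Lf$.
\end{lemma}

\begin{proof}
The functions $N_n^{-1/2}u_n(t_n+sN_n^{-2},\Psi_n(z))$ are bounded in
$L^\infty H^1_{\rm loc}$. By the equation, their $s$-derivatives are bounded in
$L^\infty H^{-1}_{\rm loc}$. By the theorems of Rellich and Arzel\`a--Ascoli, a
subsequence converges in $L^5_{\rm loc}(\R^3)$, locally uniformly in $s$. This
suffices to pass to the limit in the equation. The bounds on $U$ follow from
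lower semicontinuity.

The same argument applies without the nonlinearity. The limit is then
determined by its initial value, which proves the first claim in b). The second
follows by dominated convergence, since
$P_{LN_n}=\int\vartheta(s)e^{isN_n^{-2}\Delta}ds$ with a Schwartz function
$\vartheta$ independent of $n$.
\end{proof}

Two frames are \emph{equivalent} if
\[
|\log(N_n/N_n')|+N_n^2|t_n-t_n'|+N_nd(x_n,x_n')
\]
is bounded, and \emph{orthogonal} if this quantity tends to infinity.

\begin{lemma}\label{lem:bessel}
Let $\|\phi_n\|_{H^1}\leq B$. Suppose that $e^{it_n^j\Delta}\phi_n\wk\psi^j$ in
finitely many pairwise orthogonal frames $(N_n^j,t_n^j,x_n^j)$. Then
$\sum_j\|\nabla\psi^j\|_{L^2}^2\leq B^2$.
\end{lemma}

\begin{proof}
We first show that, for two orthogonal frames and
$\zeta,\zeta'\in C_0^\infty(\R^3)$,
\[
p_n:=\lb e^{-it_n\Delta}\zeta_n,e^{-it_n'\Delta}\zeta_n'\rb_{H^1}\to0 .
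\]
We may pass to subsequences. By \eqref{eq:zeta},
$|p_n|\ls\min\{N_n/N_n',N_n'/N_n\}$, so we may assume that $N_n/N_n'$ is
constant. If $N_n^2|t_n-t_n'|\to\infty$, split $\zeta_n'$ by means of $S_{LN_n}$
with a large dyadic $L$. By (E) and \eqref{eq:zeta} with $r=1$, the low
frequency part contributes $o(1)$. The rest has $H^1$-norm $O(1/L)$. If instead
$N_n^2(t_n-t_n')$ converges, then $N_nd(x_n,x_n')\to\infty$. Thus
$\zeta_n'\wk0$ in the first frame, and Lemma \ref{lem:limit} b) gives $p_n\to0$.

Pairing $\phi_n$ with $\sum_je^{-it_n^j\Delta}\zeta_n^j$ now yields
\[
\Big|\sum_j\lb\psi^j,\zeta^j\rb_{\dot H^1}\Big|\leq
B\Big(\sum_j\|\nabla\zeta^j\|_{L^2}^2\Big)^{1/2}
\]
for arbitrary $\zeta^j\in C_0^\infty(\R^3)$. Let $\zeta^j\to\psi^j$ in
$\dot H^1$.
\end{proof}

The next lemma says that the wave entering a concentration event is the free
evolution of the initial data. On tori, this weak scattering behaviour was
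found in \cite{Kw}.

\begin{lemma}\label{lem:incoming}
In Lemma \ref{lem:limit} a), assume that $I_n=[0,\tau_n)$ with $\tau_n\to0$,
that $\|u_n\|_{Y^1(I_n)}$ is bounded, and that
$e^{it_n\Delta}u_n(0)\wk\psi'$. Then
$\psi'=\lim_{s\to-\infty}e^{-is\Delta}U(s)$.
\end{lemma}

\begin{proof}
Fix $\zeta\in C_0^\infty(\R^3)$ and $T>0$. Put
$I_n'=I_n\cap(-\infty,t_n-TN_n^{-2})$ and
$v_n=e^{i(t-t_n)\Delta}(1-\Delta)\zeta_n$. Duhamel's formula gives
\[
\big\lb e^{iTN_n^{-2}\Delta}u_n(t_n-TN_n^{-2})-e^{it_n\Delta}u_n(0),\zeta_n\big\rb_{H^1}
=-i\int_{I_n'}\int_MF(u_n)\overline{v_n}.
\]
By Lemma \ref{lem:limit}, the left side tends to
$\lb e^{iT\Delta}U(-T)-\psi',\zeta\rb_{\dot H^1}$. It remains to show that the
right side vanishes in the iterated limit $n\to\infty$, $T\to\infty$.

Decompose $v_n=\sum_NP_Nv_n$ and write $N=\lambda N_n$. By \eqref{eq:zeta} and
Bernstein's inequality,
\[
N^{-1}\|P_Nv_n(t)\|_{L^2}\ls\min\{\lambda^{-1},\lambda^{1/2}\}.
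\]
In view of \eqref{eq:weak} with $L=1$ and \eqref{eq:str}, the contributions are
summable over $\lambda\in2^\Z$, uniformly in $n$ and $T$. So we may fix
$\lambda$. On $I_n'$ we have $T\lambda^2N^{-2}\leq|t-t_n|\leq\tau_n$. For large
$n$, the definition of $\kappa$ and \eqref{eq:zeta} give
\[
\|P_Nv_n\|_{L^\infty(I_n'\times M)}\ls_\lambda\kappa(T\lambda^2)N^{5/2}.
\]
Interpolating with \eqref{eq:str} for $q=23/4$, we get
\[
N^{-5/3}\|P_Nv_n\|_{L^6(I_n'\times M)}\ls_\lambda\kappa(T\lambda^2)^{1/24}.
\]
By \eqref{eq:weak} and (E), the iterated upper limit of this contribution is
$\ls L^{-\delta/2}$ for every $L$, and hence it is zero.
\end{proof}

\subsection{The a priori bound}
\begin{prop}\label{prop:apriori}
For every $B$ there are $K$ and $\tau\in(0,1]$ such that every solution
$u\in X^1(I)$ with $|I|\leq\tau$ and $\|u\|_{L^\infty(I;H^1)}\leq B$ satisfies
$\|u\|_{Z(I)}\leq K$.
\end{prop}

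\begin{proof}
Let $K^6=C_*(B)B^2+1$, and suppose that no $\tau$ works. After translating and
shortening the intervals, we find solutions $u_n$ on $I_n=[0,\tau_n)$ with
$\tau_n\to0$, $\|u_n(t)\|_{H^1}\leq B$ and $\|u_n\|_{Z(I_n)}=K$. By Lemma
\ref{lem:ZX} they are bounded in $X^1(I_n)$. Extend them to $\R$ as free waves.
In this proof, implicit constants may depend on $B$.

Define $h_n(N,t,x)=N^{-1/2}P_Nu_n(t,x)$ on $\{1,2,4,\ldots\}\times I_n\times M$,
and give this space the measure $d\nu=N^5dx\,dt$ on each sheet. By definition,
and by \eqref{eq:str},
\begin{equation}\label{eq:h}
\int|h_n|^6d\nu=K^6,\qquad\int|h_n|^{23/4}d\nu\ls1 .
\end{equation}
Bernstein's inequality, the equation and $\|F(u_n)\|_{L^{6/5}}\ls1$ imply
\begin{equation}\label{eq:lip}
|h_n|+N^{-1}|\nabla h_n|+N^{-2}|\partial_th_n|\ls1 .
\end{equation}

{\it a) Reduction to finitely many cells.} Fix $\eta\in(0,1)$. Since
$\|P_Nu_n(t)\|_{L^6}\ls1$, the sheets with $N^2\tau_n<\eta$ contribute $O(\eta)$
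to the first integral in \eqref{eq:h}. The set $\{|h_n|\leq\eta\}$ contributes
$O(\eta^{1/4})$. Let $\Omega_n$ be the remaining set. By \eqref{eq:lip}, each
point of $\Omega_n$ has a neighbourhood of $\nu$-measure $\gs\eta^4$, no larger
than the scale of a cell, on which $|h_n|>\eta/2$. By the second bound in
\eqref{eq:h}, $\Omega_n$ meets only $O_\eta(1)$ cells, counting all sheets.

Pass to a subsequence on which this number is constant, and choose a point of
$\Omega_n$ in each of these cells. This defines finitely many frames, since
$N^2\geq\eta/\tau_n\to\infty$ on $\Omega_n$. Along a further subsequence, any
two of them are equivalent or orthogonal. Select one frame
$(N_n^j,t_n^j,x_n^j)$ from each equivalence class. Then, for some $R$
independent of $n$, $\Omega_n$ is covered by the sets
\[
\Omega_n^j=\big\{R^{-1}\leq N/N_n^j\leq R,\ (N_n^j)^2|t-t_n^j|\leq R,\
N_n^jd(x,x_n^j)\leq R\big\}.
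\]

{\it b) Passage to the limit.} Along another subsequence, Lemma
\ref{lem:limit} a) provides $U^j$ and $J^j$ in the $j$-th frame, and
$e^{it_n^j\Delta}u_n(0)\wk\psi^j$. By Lemma \ref{lem:limit} b) and
\eqref{eq:lip}, the rescalings of $P_{LN_n^j}u_n$ converge pointwise and
boundedly to $P_LU^j$. Changing variables and using Lemmas \ref{lem:eucl} and
\ref{lem:incoming}, we obtain
\[
\limsup_{n\to\infty}\int_{\Omega_n^j}|h_n|^6d\nu\leq
\sum_LL^2\|P_LU^j\|_{L^6(J^j\times\R^3)}^6\leq C_*(B)\|\nabla\psi^j\|_{L^2}^2 .
\]
Summation in $j$ and Lemma \ref{lem:bessel} give
$K^6\leq C_*(B)B^2+O(\eta^{1/4})$. For small $\eta$ this contradicts the choice
of $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main-tech} (2)]
Let $[0,T^*)$ be the maximal interval of existence in $H^1$. By the
conservation laws, $\|u(t)\|_{H^1}\leq B$, with $B$ determined by the bound on
$\|\phi\|_{H^1}$. Proposition \ref{prop:apriori} and Lemma \ref{lem:ZX} give
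$\|u\|_{X^1([a,b))}\leq C(B)$ whenever $b<T^*$ and $b-a\leq1$. If $T^*<\infty$,
then $e^{-it\Delta}u(t)$ has bounded $2$-variation in $H^1$ on $[0,T^*)$. It
therefore has a limit at $T^*$, and part (1) extends the solution. Hence
$T^*=\infty$.

By part (1), $H^s$ regularity persists. Divide each unit interval into $O_B(1)$
intervals $[a,b)$ on which the $Z$-norm is small. On each of them
\eqref{eq:quintic} gives $\|u\|_{X^s([a,b))}\ls\|u(a)\|_{H^s}$, and this yields
the exponential bound. Applying \eqref{eq:quintic} in the same way to the
difference of two solutions, first in $X^1$ and then in $X^s$, gives the
Lipschitz bound.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:ex}}\label{app}
\noindent
In cases (i) and (ii) we normalize the periodic geodesic flow to have $2\pi$ as
a period. Let $\|\cdot\|$ be the distance to $\Z$, and put
\[
H(\tau)=\min_{q\in\N}\big(q+N^2\|q\tau\|\big),\qquad
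k(t,\sigma)=\sum_{n\in\Z}\beta\Big(\frac n{CN}\Big)e^{-itn^2-in\sigma},
\]
where $C$ is a large constant. Dirichlet's lemma and the Weyl bound
\cite[Lemma 3.18]{B93}, see also \cite[Lemma 2.2]{KV}, give
\begin{equation}\label{eq:weyl}
\sup_\sigma|k(t,\sigma)|\ls NH(t/2\pi)^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:wave}
On a closed manifold of dimension $d\geq2$, for $\lambda\geq1$,
\[
\sup_{x,y}\int_0^{2\pi}\big|[\beta(\Lambda/\lambda)e^{i\sigma\Lambda}](x,y)\big|\,d\sigma
\ls\lambda^{d-1}.
\]
\end{lemma}

\begin{proof}
The group $e^{i\sigma\Lambda}$ is a Fourier integral operator associated with
the geodesic flow, see \cite[Theorem 29.1.1 and Proposition 25.3.3]{Ho}. For
$\sigma$ in a compact interval, its kernel is a smooth function plus a finite
sum of integrals
$\int_{\R^d}e^{i\Phi(\sigma,x,y,\xi)}a(\sigma,x,y,\xi)\,d\xi$. Here $a$ is a
symbol of order zero supported in a small conic neighbourhood, on which $\Phi$
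is real, homogeneous of degree one in $\xi$, and satisfies
$|\partial_\sigma\Phi|\sim|\xi|$.

Let $W_L$ be the smooth dyadic piece $|\xi|\sim L$ of such an integral. Two
integrations by parts in $|\xi|$ give
$|W_L|\ls L^d\int(1+L|\Phi(\sigma,x,y,\omega)|)^{-2}d\omega$, where $\omega$
runs over the unit vectors in that neighbourhood. Since
$|\partial_\sigma\Phi|\sim1$ there, $\|W_L\|_{L^1_\sigma}\ls L^{d-1}$.

Up to an operator with uniformly bounded kernel,
$\beta(\Lambda/\lambda)e^{i\sigma\Lambda}$ is the convolution in $\sigma$ of
$e^{i\sigma\Lambda}$ with $\lambda\check\beta(\lambda\sigma)\beta(\sigma)$. The
pieces with $L\leq\lambda$ contribute $O(\lambda^{d-1})$. For $L>\lambda$, first
integrate by parts $d$ times in the convolution variable. This gains a factor
$(\lambda/L)^d$, and the sum is again $O(\lambda^{d-1})$.
\end{proof}

\begin{lemma}\label{lem:kernel}
Let $\gamma=0.99$. There is a self-adjoint operator $\tD$ commuting with
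$\Delta$, with $\Delta-\tD$ bounded on $L^2$, such that
$\|S_Ne^{it\tD}\|_{L^1\to L^\infty}\ls N^3H(t/2\pi)^{-1/2}$. In case \emph{(ii)},
and in case \emph{(iii)} if the sphere is not round, there is $b\neq0$ with
\begin{equation}\label{eq:two}
\|S_Ne^{it\tD}\|_{L^1\to L^\infty}\ls N^3\big(H(t/2\pi)H(bt/2\pi)\big)^{-\gamma/2}.
\end{equation}
\end{lemma}

\begin{proof}
{\it a)} Consider a closed manifold of dimension $d\in\{2,3\}$ whose geodesic
flow has period $2\pi$. By \cite{DG,W77,CdV} there is an integer $\alpha$ such
that every eigenvalue $\lambda$ of $\Lambda$ satisfies
$|\lambda-n(\lambda)-\alpha/4|\ls(1+\lambda)^{-1}$ for some $n(\lambda)\in\Z$.
As in \cite{H13}, put $D=n(\Lambda)$ and $\tD=-(D+\alpha/4)^2$. For
$c\in\{2,4\}$,
\[
\beta\Big(\frac\Lambda{cN}\Big)e^{it\tD}=\frac{e^{-it\alpha^2/16}}{2\pi}
\int_0^{2\pi}k(t,\sigma+t\alpha/2)\,\beta\Big(\frac\Lambda{cN}\Big)e^{i\sigma D}d\sigma .
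\]
Replacing $e^{i\sigma D}$ by $e^{i\sigma(\Lambda-\alpha/4)}$ changes the kernel
of $\beta(\Lambda/cN)e^{i\sigma D}$ by $O(N^{d-1})$. Indeed, the difference of
the multipliers is $O(1/L)$ at frequency $L$, so by Bernstein's inequality each
dyadic $L\ls N$ contributes $O(L^{d-1})$. Hence Lemma \ref{lem:wave} and
\eqref{eq:weyl} bound the kernel of the left side by
$O(N^dH(t/2\pi)^{-1/2})$. This settles (i).

{\it b)} In case (ii) take $\tD=\tD_\Sigma+\Delta_{\S^1}$, where $\Sigma$ is the
surface. The eigenvalues of $-\Delta_{\S^1}$ are $bn^2$ for some $b>0$. We may
insert frequency cutoffs at scale $N$ in each factor, since $S_N$ is bounded on
$L^\infty$. The kernel then factorizes, and part a) and \eqref{eq:weyl} give the
bound $N^3(H(t/2\pi)H(bt/2\pi))^{-1/2}$.

{\it c)} In case (iii), $\Delta=\Delta_0+b\partial_\theta^2$ with $b>-1$. Here
$\Delta_0$ is the round Laplacian, and $\partial_\theta$ generates the Hopf
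action $x\mapsto e^{i\theta}x$ on $\S^3\subset\mathbb C^2$. The volume form is a
multiple of the round one. Put $D=\sqrt{1-\Delta_0}$ and $\tD=\Delta-1$. The
operators $D$ and $-i\partial_\theta$ commute, have integer spectrum, and are
$O(N)$ on the range of $S_N$. Thus $S_Ne^{it\tD}=S_NA_1A_2$ with
\[
A_1=\beta(D/CN)e^{-itD^2},\qquad
A_2f=\frac1{2\pi}\int_0^{2\pi}k(bt,\theta)f(e^{i\theta}\cdot)\,d\theta .
\]
The projector onto $D=n$ has kernel $n\sin(n\varrho)/(2\pi^2\sin\varrho)$, where
$\varrho$ is the round distance. So $A_1$ has kernel
$-\partial_\sigma k(t,\varrho)/(4\pi^2\sin\varrho)$. The numerator vanishes at
$\varrho=0,\pi$. By Bernstein's inequality for trigonometric polynomials and
\eqref{eq:weyl}, this kernel is
$O(N^3H(t/2\pi)^{-1/2}(1+N\sin\varrho)^{-1})$.

For given $x,y$ there is $\theta_0$ with
$\cos\varrho(x,e^{i\theta}y)=|x\cdot\overline y|\cos(\theta-\theta_0)$. Hence
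$\sin\varrho(x,e^{i\theta}y)\geq|\sin(\theta-\theta_0)|$. Finally, H\"older's
inequality with $r=200$, the bound $\|k(bt,\cdot)\|_{L^2}\ls N^{1/2}$ and
\eqref{eq:weyl} give
\[
\int_0^{2\pi}\frac{|k(bt,\theta)|\,d\theta}{1+N|\sin(\theta-\theta_0)|}
\ls N^{\frac1r-1}\|k(bt,\cdot)\|_{L^r}\ls H(bt/2\pi)^{-\gamma/2}.
\]
Both claims follow.
\end{proof}

\subsection*{Proof of (E)}
Let $TN^{-2}\leq|t|\leq T^{-1}$ and $\tau=t/2\pi$. For every $q\in\N$, either
$q>1/(2|\tau|)$ or $N^2\|q\tau\|\geq N^2|\tau|$. Hence $H(\tau)\gs T$. Also
$\|e^{it\Delta}-e^{it\tD}\|_{L^2\to L^2}\ls|t|$. Bernstein's inequality and
Lemma \ref{lem:kernel} therefore give $\kappa(T)\ls T^{-1/2}$.

\subsection*{Proof of (L)}
In case (i), which includes the round sphere, \cite[Lemma 3.5]{H13} gives
$\|u\|_{L^p([0,1]\times M)}\ls N^{3/2-5/p}$ for waves of frequency $N$ and all
$p>4$. Its proof uses only the spectral clustering quoted above. Taking $p=9/2$
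in Lemma \ref{lem:const} proves (L). In the other cases we use \eqref{eq:two},
and we may assume that $N$ is large.

{\it a)} Let $f$ have frequency $N$ and $\|f\|_{L^2}\leq1$. Let $n$ be the
number of $N$-intervals on which $\sup_{t,x}|e^{it\tD}f|>N^{3/2}/A$. We claim
that, for a small $c>0$,
\begin{equation}\label{eq:times}
n\ls A^{5/2}\qquad\text{if }0<A\leq cN^{\gamma/2}.
\end{equation}
We may assume $n\geq1$, so that $A\gs1$. For each of these intervals choose a
point $(t_i,x_i)$ at which the level is exceeded. Cauchy--Schwarz gives
$n^2N^3A^{-2}\leq\sum_{i,j}\|S_N^2e^{i(t_i-t_j)\tD}\|_{L^1\to L^\infty}$. By
\eqref{eq:two}, with $\tau_i=t_i/2\pi$ or with $\tau_i=bt_i/2\pi$,
\begin{equation}\label{eq:TT}
n^2A^{-2}\ls\sum_{i,j}H(\tau_i-\tau_j)^{-\gamma}.
\end{equation}

{\it b)} For $1\leq h\leq N$ let $\mathcal P(h)$ be the number of pairs with
$H(\tau_i-\tau_j)\leq h$. For such a pair there is $q\leq h$ with
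$\|q(\tau_i-\tau_j)\|\leq hN^{-2}$. Put $\mathcal T(l)=\sum_ie^{2\pi il\tau_i}$
and $d_h(l)=\#\{q\leq h:q\mid l\}$. Majorizing by a Fej\'er kernel of degree
$\sim N^2/h$, we find
\[
\mathcal P(h)\ls\frac h{N^2}\sum_{q\leq h}\sum_{|l|\leq N^2/h}|\mathcal T(ql)|^2
\ls\frac{h^2n^2}{N^2}+\frac h{N^2}\sum_{0<l\leq N^2}d_h(l)|\mathcal T(l)|^2 .
\]
Each arc of length $N^{-2}$ in $\R/\Z$ contains $O(1)$ of the $\tau_i$. So the
large sieve inequality gives $\sum_{l\leq N^2}|\mathcal T(l)|^2\ls N^2n$, while
$|\mathcal T|\leq n$. With the divisor function $d(r)\ls r^{1/100}$,
\[
\sum_{0<l\leq N^2}d_h(l)^{100}\leq\sum_{q_1,\ldots,q_{100}\leq h}
\frac{N^2}{\operatorname{lcm}(q_1,\ldots,q_{100})}
\leq N^2\sum_{r\leq h^{100}}\frac{d(r)^{100}}r\ls N^2h,
\]
where in the last step we used the sharper form $d(r)\ls r^{10^{-4}}$ of the
divisor bound. H\"older's inequality now yields
\[
\mathcal P(h)\ls h^2N^{-2}n^2+(hn)^{1.01}.
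\]

{\it c)} Let $h_0=C'A^{2/\gamma}$ with a large constant $C'$. If $c$ is small,
then $1\leq h_0\leq N$. Decompose \eqref{eq:TT} dyadically in the size of $H$.
The pairs with $H>h_0$ contribute at most $h_0^{-\gamma}n^2$. Thus
\[
n^2A^{-2}\ls h_0^{-\gamma}n^2+h_0^{0.02}n^{1.01}.
\]
The first term can be absorbed. Hence $n^{0.99}\ls A^{2.05}$, which proves
\eqref{eq:times}.

{\it d)} To return to $\Delta$, write
$e^{it\Delta}f=\sum_j\frac{(it)^j}{j!}e^{it\tD}(\Delta-\tD)^jf$. If the sum
exceeds $N^{3/2}/A$ in modulus, then for some $j$ the $j$-th term exceeds
$2^{-j-1}N^{3/2}/A$. Apply \eqref{eq:times} to the normalized terms, with
$A_j=2^{j+1}M_0^jA/j!$, where $M_0=1+\|\Delta-\tD\|_{L^2\to L^2}$. This is
allowed for $A\leq N^{10/21}$ and large $N$, because $A_j\ls A$ and
$10/21<\gamma/2$. We conclude that $m_k(A)\neq0$ for at most
$O(\sum_jA_j^{5/2})=O(A^{5/2})$ indices $k$. Since $m_k(A)\ls A^2$ by
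\eqref{eq:count}, condition (L) follows. \qed

\begin{thebibliography}{99}
\bibitem{B89} J. Bourgain, \emph{On $\Lambda(p)$-subsets of squares}, Israel J.
Math. 67 (1989), 291--311.
\bibitem{B93} J. Bourgain, \emph{Fourier transform restriction phenomena for
certain lattice subsets and applications to nonlinear evolution equations. I},
Geom. Funct. Anal. 3 (1993), 107--156.
\bibitem{BGT04} N. Burq, P. G\'erard, N. Tzvetkov, \emph{Strichartz
inequalities and the nonlinear Schr\"odinger equation on compact manifolds},
Amer. J. Math. 126 (2004), 569--605.
\bibitem{BGT05} N. Burq, P. G\'erard, N. Tzvetkov, \emph{Multilinear
eigenfunction estimates and global existence for the three dimensional
nonlinear Schr\"odinger equations}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005),
255--301.
\bibitem{CW} M. Chen, H. Wang, \emph{Global well-posedness for the
energy-critical focusing NLS on $\T^3$}, arXiv:2611.07740.
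\bibitem{CdV} Y. Colin de Verdi\`ere, \emph{Sur le spectre des op\'erateurs
elliptiques \`a bicaract\'eristiques toutes p\'eriodiques}, Comment. Math.
Helv. 54 (1979), 508--522.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao,
\emph{Global well-posedness and scattering for the energy-critical nonlinear
Schr\"odinger equation in $\R^3$}, Ann. of Math. 167 (2008), 767--865.
\bibitem{DZZ} Y. Deng, Y. Zhang, Z. Zhao, \emph{Sharp bilinear eigenfunction
estimate, anisotropic Strichartz estimate, and energy-critical NLS},
arXiv:2509.09565.
\bibitem{DG} J. Duistermaat, V. Guillemin, \emph{The spectrum of positive
elliptic operators and periodic bicharacteristics}, Invent. Math. 29 (1975),
39--79.
\bibitem{HHK} M. Hadac, S. Herr, H. Koch, \emph{Well-posedness and scattering
for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire 26 (2009), 917--941; erratum, 27 (2010), 971--972.
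\bibitem{H13} S. Herr, \emph{The quintic nonlinear Schr\"odinger equation on
three-dimensional Zoll manifolds}, Amer. J. Math. 135 (2013), 1271--1290.
\bibitem{HS} S. Herr, N. Strunk, \emph{The energy-critical nonlinear
Schr\"odinger equation on a product of spheres}, Math. Res. Lett. 22 (2015),
741--761.
\bibitem{HTT} S. Herr, D. Tataru, N. Tzvetkov, \emph{Global well-posedness of
the energy-critical nonlinear Schr\"odinger equation with small initial data in
$H^1(\T^3)$}, Duke Math. J. 159 (2011), 329--349.
\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential
operators IV}, Springer, 1985.
\bibitem{HuS} X. Huang, C. Sogge, \emph{Strichartz estimates for the
Schr\"odinger equation on Zoll manifolds}, arXiv:2505.00884.
\bibitem{IP} A. Ionescu, B. Pausader, \emph{The energy-critical defocusing NLS
on $\T^3$}, Duke Math. J. 161 (2012), 1581--1612.
\bibitem{IPS} A. Ionescu, B. Pausader, G. Staffilani, \emph{On the global
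well-posedness of energy-critical Schr\"odinger equations in curved spaces},
Anal. PDE 5 (2012), 705--746.
\bibitem{KT} M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J.
Math. 120 (1998), 955--980.
\bibitem{KV} R. Killip, M. Vi\c{s}an, \emph{Scale invariant Strichartz
estimates on tori and applications}, Math. Res. Lett. 23 (2016), 445--472.
\bibitem{Kw} B. Kwak, \emph{Global well-posedness of the energy-critical
nonlinear Schr\"odinger equations on $\T^d$}, arXiv:2411.18163.
\bibitem{PTW} B. Pausader, N. Tzvetkov, X. Wang, \emph{Global regularity for
the energy-critical NLS on $\S^3$}, Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire 31 (2014), 315--338.
\bibitem{So} C. Sogge, \emph{Localized $L^p$-estimates of eigenfunctions: a
note on an article of Hezari and Rivi\`ere}, Adv. Math. 289 (2016), 384--396.
\bibitem{St} N. Strunk, \emph{Global well-posedness of the energy-critical
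defocusing NLS on rectangular tori in three dimensions}, Differential Integral
Equations 28 (2015), 1069--1084.
\bibitem{W77} A. Weinstein, \emph{Asymptotics of eigenvalue clusters for the
Laplacian plus a potential}, Duke Math. J. 44 (1977), 883--892.
\end{thebibliography}

\end{document}
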